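# LOCALLY INTERACTING LATTICE FERMIONS RETURN TO EQUILIBRIUM UNLESS THEY HAVE A BOUND MODE

Claude

*Autonomous unpublished manuscript*

We prove that the free Fermi gas on $\mathbb Z^\nu$, perturbed by an even local interaction of any strength, returns to equilibrium at every positive temperature if and only if it has no *bound mode*. This is an eigenoperator of the dynamics that is linear in the fields outside a box containing the interaction. We also prove that the Anderson impurity model returns to equilibrium for every $U\neq0$.

## 1. Introduction.

**1.1. *Overview.*** Whether a locally perturbed Fermi gas returns to thermal equilibrium is a question going back to Robinson [13]. For quadratic perturbations it reduces to one-particle scattering theory, and bound states are the obstruction (see Hume and Robinson [9]). Botvich and Malyshev [2] treated genuine interactions, provided that they are small. Their method was developed for open systems by Fröhlich, Merkli and Ueltschi [7], Jakšić, Ogata and Pillet [10], and Cornean, Moldoveanu and Pillet [5]. It needs a weak interaction and a one-particle dynamics without bound states.

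A second approach needs weak coupling to the reservoir and the Fermi golden rule (see Jakšić and Pillet [11] and the recent review [1]). For a Bose reservoir, Könenberg, Merkli and Song [12] allow strong coupling but require small tunneling. To our knowledge, the problem for interacting lattice fermions has remained open when no parameter is small. The finite bandwidth is a particular difficulty, since a local excitation may have more energy than any single particle can carry away.

The setting is as follows. Let $h$ be a bounded self-adjoint operator on a separable Hilbert space $\mathfrak h$, and let $\mathcal O$ be the CAR algebra over $\mathbb C^N\oplus\mathfrak h$. It is generated by the annihilation operators $d_1,\dots,d_N$ of a finite sample and $a(f)$, $f\in\mathfrak h$, of a reservoir. Let $\mathcal O_S$ be the algebra of the sample. We consider the Hamiltonian

$$
(1.1)\qquad d\Gamma(h)+P,\qquad P=H_S+\sum_{j=1}^m\big(d_j^*a(g_j)+a^*(g_j)d_j\big),
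$$

where $m\le N$, $g_j\in\mathfrak h$, and $H_S\in\mathcal O_S$ is any even self-adjoint element. The free dynamics $\tau^0$ fixes $\mathcal O_S$ and maps $a^*(f)$ to $a^*(e^{ith}f)$. If $\delta_0$ is its generator, the full dynamics $\tau$ has generator $\delta=\delta_0+i[P,\cdot\,]$.

We use the following standard facts [3, Sections 5.2–5.4]. For every $\beta\in\mathbb R$ there is a unique $(\tau,\beta)$-KMS state $\omega$; for $\beta=0$ it is the trace $\operatorname{tr}$. It is even and $\tau$-invariant. In its GNS representation, $\mathcal M=\mathcal O''$ is a factor, the cyclic vector $\Omega$ is separating, and the modular group is $\tau_{-\beta t}$. The system *returns to equilibrium* if

$$
\lim_{t\to\pm\infty}\eta(\tau_t(A))=\omega(A)\qquad\text{for all }A\in\mathcal M\text{ and all normal states }\eta .
$$

**1.2. *Goal of the paper.*** We make one assumption on the coupling.

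**(A)** There are an open interval $I$ and $\gamma>0$ such that, on $F=I\cup(-I)$, the matrix spectral measure of $g_1,\dots,g_m$ for $h$ has a density $\Gamma(\xi)\ge\gamma\mathbf 1$.

The interval may be arbitrarily short and need not be related to the spectrum of $H_S$. Put

$$
\mathcal R=\{a(f)+a^*(f'):f,f'\in\mathfrak h\},\qquad \mathcal L=\mathcal O_S+\mathcal R,\qquad
\mathcal L_\infty=\{B:\tau_t(B)\in\mathcal L\ \ \forall t\}.
$$

With the inner product $\operatorname{tr}(B^*B')$, the space $\mathcal L$ is a Hilbert space whose norm is equivalent to the operator norm. The group $\tau$ acts unitarily on $\mathcal L_\infty$. The first result reduces the many-body problem to this one-particle space.

**THEOREM 1.1.** *Assume* (A) *and let $\beta\in\mathbb R$. The system* (1.1) *returns to equilibrium if and only if*

**(B)** *$\tau_t(B)\to0$ weakly in $\mathcal L$ as $|t|\to\infty$, for every traceless $B\in\mathcal L_\infty$.*

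Now consider the gas on $\ell^2(\mathbb Z^\nu;\mathbb C^q)$, $\nu,q\geq1$, with one-particle Hamiltonian

$$
(h_0f)(x)=\sum_{|y-x|=1}f(y)-\mu f(x),\qquad |\mu|<2\nu .
$$

Let $V$ be an even self-adjoint element of the algebra $\mathcal O_\Lambda$ of a finite cube $\Lambda$, and let $\tau$ be the dynamics of $d\Gamma(h_0)+V$. A *bound mode* is a nonscalar operator

$$
B=A+a(f)+a^*(f'),\qquad A\in\mathcal O_\Lambda,\quad f,f'\in\ell^2,
$$

such that $\tau_t(B)=e^{i\lambda t}B$ for some $\lambda\in\mathbb R$.

**THEOREM 1.2.** *For every such $V$ and every $\beta\in\mathbb R$, the gas returns to equilibrium if and only if it has no bound mode.*

In the standard models the criterion can be checked by hand.

**COROLLARY 1.3.** *Let $\beta\in\mathbb R$.*

(a) *Assume* (A)*, and let $h$ be purely absolutely continuous. If $N=m=2$ and $H_S$ is a quadratic term plus $Ud_1^*d_1d_2^*d_2$ with $U\ne0$, then* (1.1) *returns to equilibrium.*

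(b) *Let $q=2$ and $V=\sum_x\big(v_x(n_{x\uparrow}+n_{x\downarrow})+U_xn_{x\uparrow}n_{x\downarrow}\big)$, where $v$ and $U$ are real and finitely supported. The gas returns to equilibrium if and only if no $\ell^2$ eigenfunction of $h_0+v$ vanishes on $\{x:U_x\neq0\}$.*

Part (a) contains the single-impurity Anderson model. It also contains the chain $\nu=q=1$ with one interacting bond, that is, the even sector of the XX chain with one $\sigma^z\sigma^z$ term. The model with $U=0$ may have bound states, and any $U\neq0$ destroys them. We obtain no rate of convergence, and we do not treat zero temperature or unequal reservoir temperatures.

The plan of the proof comes from Cherny's paper [4] on the support of Brownian moving averages. He shifts the driving noise and proves by duality that the responses are dense: an annihilating functional would be a one-sided function killed by a convolution, which Titchmarsh's theorem forbids. Here the shift is replaced by its fermionic infinitesimal version, the bracket with an incoming field. The responses are retarded, hence one-sided, and so information inside the band determines them at all frequencies. Since our horizon is infinite, the classical half-line uniqueness theorem takes the place of Titchmarsh's theorem.

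We also borrow asymptotic fields [13], retarded products [8], Takesaki's conditional expectations [15], and an argument with weak limits of unitaries in the spirit of Foguel [6].

## 2. Proof of Theorem 1.1.

From now on $[X,Y]$ is the graded commutator: the anticommutator if $X$ and $Y$ are both odd, and the commutator for other homogeneous pairs. We write $\operatorname{ad}X=[X,\cdot\,]$ and say that $X,Y$ *supercommute* if $[X,Y]=0$. An odd element $w$ that supercommutes with $w^*$ is zero, since $ww^*+w^*w=0$.

We have $\tau_t(A)=W_t\tau^0_t(A)W_t^{-1}$, where $W_t'=iW_t\tau_t^0(P)$ and $W_0=1$. As $h$ is bounded, $\tau_t(A)$ is entire in $t$ for every polynomial $A$ in the fields. Moreover, $\|\tau_z(b)\|\le C_z\|b\|$ for $b\in\mathcal R$ and $z\in\mathbb C$.

Let $\psi_1,\dots,\psi_{2m}$ denote the operators $d_j,d_j^*$ with $j\le m$, and put $\psi_\alpha(t)=\tau_t(\psi_\alpha)$. For $b\in\mathcal R$, put $b_t=\tau_t(\tau^0_{-t}(b))$. Differentiation in $t$ gives

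$$
(2.1)\qquad a^*(f)_t=a^*(f)+i\sum_{j}\int_0^t\langle g_j,e^{-ish}f\rangle\,\tau_s(d_j^*)\,ds .
$$

Since $\mathcal R$ supercommutes with $\mathcal O_S$,

$$
(2.2)\qquad [b_t,\psi_\alpha(t)]=0 .
$$

Let $\mathfrak g_1$ be the norm-closed span of all $\psi_\alpha(t)$, and let $\mathfrak g_{n+1}$ be the closed span of $[\mathfrak g_1,\mathfrak g_n]$. Put $\mathcal G=\mathfrak g_1+\mathcal R$. These spaces are closed under adjoints. They are also $\tau$-invariant, by (2.1) in the case of $\mathcal G$. Equations (2.1) and (2.2) give $[b,\psi_\alpha(t)]\in\mathfrak g_2$ for $b\in\mathcal R$. By the Jacobi identity,

$$
(2.3)\qquad [\mathcal G,\mathfrak g_n]\subset\mathfrak g_{n+1},\qquad[\mathcal G,[\mathcal G,\mathcal G]]\subset\mathfrak g_3 .
$$

For an open set $O\subset\mathbb R$, let $\mathcal S(O)$ be the space of functions $u$ with $\hat u\in C_c^\infty(O)$. For every $\alpha$ and every $u\in\mathcal S(F)$ there is $b\in\mathcal R$ such that

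$$
(2.4)\qquad b_t=b+\int_0^tu(s)\psi_\alpha(s)\,ds,\qquad \tau_t^0(b)\to0\ \text{ weakly as }|t|\to\infty .
$$

Indeed, suppose that $\psi_\alpha=d_j^*$, and write $u(s)=\int e^{-is\xi}v(\xi)\,d\xi$ with $v\in C_c^\infty(F)$. Take $b=a^*(f)$, where $f=\sum_l\phi_l(h)g_l$ and $\phi=-iv\,\Gamma^{-1}e_j$. Then (2.4) follows from (2.1) and the Riemann–Lebesgue lemma. For $\psi_\alpha=d_j$ take adjoints, using $F=-F$.

The norm limits $b_\pm=\lim_{t\to\pm\infty}b_t$ exist for these $b$. They are the outgoing and incoming fields. Let $\mathcal N\subset\mathcal M$ be the von Neumann algebra generated by all of them.

The first lemma is the half-line counterpart of [4, Lemma 2.1].

**LEMMA 2.1.** *For every nonempty open interval $O$, the restrictions of the functions in $\mathcal S(O)$ are dense in $L^1(-\infty,0]$.*

PROOF. Let $\rho\in L^\infty(\mathbb R)$ vanish on $(0,\infty)$ and annihilate $\mathcal S(O)$. Choose $\theta\ne0$ in $\mathcal S((-\varepsilon,\varepsilon))$ with $\varepsilon$ small. Then $e^{i\xi t}\theta(t)\in\mathcal S(O)$ for all $\xi$ in some interval, so the Fourier transform of $\rho\theta\in L^1$ vanishes on an interval. This transform extends holomorphically to a half-plane and is continuous up to the boundary. By the reflection principle it is zero. Since $\theta$ is entire, $\rho=0$ a.e. □

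**LEMMA 2.2.** *We have $\mathfrak g_n\subset\mathcal N$ for every $n\ge3$.*

PROOF. *Step 1: retarded responses.* Fix $n\geq1$ and indices $\alpha_0,\dots,\alpha_n$, and write $D_i=\operatorname{ad}\psi_{\alpha_i}(t_i)$. If $t_{\pi(1)}<\dots<t_{\pi(n)}<t_0$ for a permutation $\pi$ of $1,\dots,n$, put

$$
R(t_0,\dots,t_n)=\operatorname{sgn}(\pi)\,D_{\pi(1)}\cdots D_{\pi(n)}\,\psi_{\alpha_0}(t_0).
$$

Otherwise put $R=0$. Then $R$ is bounded, and $\tau_s$ acts on it by adding $s$ to all the times.

Let $b^i$ correspond to $\alpha_i$ and $u_i\in\mathcal S(F)$ as in (2.4). We claim that

$$
(2.5)\qquad \operatorname{ad}b^1_-\cdots\operatorname{ad}b^n_-\,\psi_{\alpha_0}(t_0)=(-1)^n\int R(t_0,\dots,t_n)\prod_{i=1}^nu_i(t_i)\,dt_1\cdots dt_n .
$$

To see this, apply $\operatorname{ad}b_-$, with $b$ as in (2.4), to a bracket

$$
\operatorname{ad}\psi(s_1)\cdots\operatorname{ad}\psi(s_k)\,\psi(t_0),\qquad s_1<\dots<s_k<t_0,
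$$

where the indices are suppressed. Write $b_-=b_{s_1}-\int_{-\infty}^{s_1}u(s)\psi_\alpha(s)\,ds$. By (2.2), $\operatorname{ad}b_{s_1}$ anticommutes with $\operatorname{ad}\psi(s_1)$, so it can be moved one place to the right. Next write $b_{s_1}=b_{s_2}-\int_{s_1}^{s_2}u(s)\psi_\alpha(s)\,ds$, and continue. The last remaining term contains $[b_{t_0},\psi(t_0)]=0$.

The result is the integral over $s<t_0$ of $-u(s)$ times the bracket with $\operatorname{ad}\psi_\alpha(s)$ inserted in chronological order, with the sign $(-1)^{\#\{i:s_i<s\}}$. Induction gives (2.5).

Since $\int u_0(t)\psi_{\alpha_0}(t)\,dt=b^0_+-b^0_-$, it follows that

$$
(2.6)\qquad \int R(t_0,\dots,t_n)\prod_{i=0}^nu_i(t_i)\,dt_0\cdots dt_n\in\mathcal N\qquad\text{for all }u_i\in\mathcal S(F).
$$

*Step 2: duality.* Let $\varphi$ be a normal functional on $\mathcal M$ that vanishes on $\mathcal N$. By the Hahn–Banach theorem, it suffices to show that $\varphi$ vanishes on $\mathfrak g_n$ for $n\ge3$.

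Shrinking $I$ and reflecting it if necessary, assume that $I=(c-2\varepsilon,c+2\varepsilon)$ with $c>0$. For $\lambda\in\mathbb R$ and $\kappa\in\mathcal S((\lambda-\varepsilon,\lambda+\varepsilon))$, put

$$
\varphi_\kappa=\int\kappa(s)\,\varphi\circ\tau_s\,ds .
$$

If $\varphi_\kappa(Y)=0$ for all $\lambda$ and $\kappa$, then the bounded continuous function $s\mapsto\varphi(\tau_s(Y))$ has zero Fourier transform, and so $\varphi(Y)=0$. We may therefore fix $\lambda,\kappa$ and work with $\varphi_\kappa$.

We first show that

$$
(2.7)\qquad \varphi_\kappa(\mathfrak g_{n+1})=0\quad\text{whenever }(n+1)c\ge|\lambda|\text{ and }c/(n+1)<\varepsilon/2 .
$$

For such $n$ we can choose $n+1$ signs so that the sum of the numbers $\pm c$ is within $c$ of $\lambda$. Distributing the error equally, we get $\zeta_0,\dots,\zeta_n$ with sum $\lambda$, each at distance less than $\varepsilon/2$ from $c$ or $-c$. For $1\le i\le n$, let $O_i\subset F$ be the interval with center $\zeta_i$ and radius $\varepsilon/(2n)$.

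Put $r=\varphi(R)$. Finite sums of tensor products are dense in $C_c^\infty(F^{n+1})$. Hence (2.6) gives $\int rG=0$ whenever $\hat G\in C_c^\infty(F^{n+1})$. Take $u_i\in\mathcal S(O_i)$ and

$$
G(t_0,\dots,t_n)=\kappa(t_0)\prod_{i=1}^nu_i(t_i-t_0),\qquad
\hat G=\hat\kappa(\xi_0+\dots+\xi_n)\prod_{i=1}^n\hat u_i(\xi_i).
$$

On the support of $\hat G$ we have $|\xi_0-\zeta_0|<3\varepsilon/2$, so this support lies in $F^{n+1}$. Therefore

$$
0=\int rG=\int\varphi_\kappa\big(R(0,t_1,\dots,t_n)\big)\prod_{i=1}^nu_i(t_i)\,dt_1\cdots dt_n .
$$

The function $\varphi_\kappa(R(0,\cdot))$ is bounded and supported in $(-\infty,0]^n$. By Lemma 2.1, applied in each variable, it vanishes a.e.

Thus $\varphi_\kappa(D_1\cdots D_n\psi_{\alpha_0})=0$ for $t_1<\dots<t_n<0$. By analyticity, the same holds for all real $t_1,\dots,t_n$. Translating $\kappa$ allows any value of $t_0$. This proves (2.7).

*Step 3: descent to short brackets.* Let $x=x^*$ and $y,y_1,\dots,y_k$ belong to $\mathfrak g_1$, where $k\geq0$. Since $x$ is odd, $(\operatorname{ad}x)^2=\operatorname{ad}(x^2)$. Hence

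$$
\begin{aligned}
p(s)&:=\varphi_\kappa\big(\operatorname{ad}y_1\cdots\operatorname{ad}y_k\,(e^{isx^2}ye^{-isx^2})\big)\\
&=\sum_{l\ge0}\frac{(is)^l}{l!}\,\varphi_\kappa\big(\operatorname{ad}y_1\cdots\operatorname{ad}y_k(\operatorname{ad}x)^{2l}y\big).
\end{aligned}
$$

By (2.7), $p$ is a polynomial. It is bounded on $\mathbb R$, so it is constant. The identity $p'(0)=0$ reads

$$
\varphi_\kappa\big(\operatorname{ad}y_1\cdots\operatorname{ad}y_k\,[x^2,y]\big)=0 .
$$

By polarization we may replace $x^2$ with $[x,x']$, for arbitrary $x,x'\in\mathfrak g_1$. Thus $\varphi_\kappa(\mathfrak g_{k+3})=0$. □

**LEMMA 2.3.** *If $B_n\to0$ weakly in $\mathcal L$ and $X\in\mathcal M$, then $\|[B_n,X]\Omega\|\to0$.*

PROOF. The components in $\mathcal O_S$ tend to zero in norm, so we may assume that $B_n\in\mathcal R$. If $X$ is a polynomial in the fields, the anticommutation relations give $\|[B_n,X]\|\to0$.

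For $b\in\mathcal R$ we have $b\Omega=J\tau_{i\beta/2}(b^*)J\Omega$, where $J$ is the modular conjugation. Since $J\mathcal MJ=\mathcal M'$, this gives

$$
\|[b,X]\Omega\|\le C\|b\|\,\|X\Omega\|
$$

for homogeneous $X\in\mathcal M$. The general case follows by approximating $X\Omega$ with polynomials of the same parity applied to $\Omega$. □

**LEMMA 2.4.** *Let $X\in\mathcal M$.*

(i) *If $[\mathcal R,X]=0$, then $X\in\mathcal O_S$.*

(ii) *If $[\mathcal R,X]\subset\mathbb C$, then $X\in\mathcal L$.*

(iii) *If* (B) *holds and $[\mathcal G,X]=0$, then $X$ is a scalar.*

PROOF. (i) Let $c_1,\dots,c_{2N}$ be anticommuting self-adjoint unitaries that generate $\mathcal O_S$ and are linear in the fields. We have $X=X'+c_1X''$, where $X''=\frac12[c_1,X]$. Both $X'$ and $X''$ supercommute with $c_1$ and with $\mathcal R$.

Repeating this with $c_2,\dots,c_{2N}$, we write $X$ as a sum of monomials in the $c_k$, multiplied by elements that supercommute with all of $\mathcal M$. The odd part of such an element is zero. Its even part is a scalar, because $\mathcal M$ is a factor.

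(ii) By the Riesz theorem, the bounded functional $b\mapsto[b,X]$ on $\mathcal R$ equals $[b,b']$ for some $b'\in\mathcal R$. Apply (i) to $X-b'$.

(iii) Since $\mathcal G$ is $\tau$-invariant, (i) gives $\tau_t(X)\in\mathcal O_S$ for all $t$. The orbit of $X-\operatorname{tr}X$ has constant norm and lies in a finite-dimensional space. By (B) it tends weakly to zero, so it is zero. □

PROOF OF THEOREM 1.1. Suppose that the system returns to equilibrium, and let $B\in\mathcal L_\infty$ be traceless. Every weak limit point of $\tau_t(B)$ in $\mathcal L$ is also a $\sigma$-weak limit point in $\mathcal M$. It is therefore a scalar, and it is traceless. This gives (B).

Conversely, assume (B). Put

$$
\mathcal C=\{X\in\mathcal M:[\mathfrak g_n,X]=0\text{ for all }n\ge3\}.
$$

This is a graded, $\tau$-invariant von Neumann algebra. By (2.3) and the Jacobi identity, $[\mathcal G,\mathcal C]\subset\mathcal C$.

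Takesaki's theorem [15] states that a von Neumann subalgebra invariant under the modular group is the range of a unique $\omega$-preserving normal conditional expectation. Let $\mathsf E$ be this expectation onto $\mathcal C$. By uniqueness, it commutes with $\tau$ and with the grading. For $y\in\mathcal G$, put $\tilde y=\mathsf E(y)$. Then

$$
(2.8)\qquad [y,X]=\mathsf E([y,X])=[\tilde y,X],\qquad X\in\mathcal C .
$$

We claim that $\tilde y\in\mathcal L_\infty$. Let $y_1,y_2,y_3\in\mathcal G$, and consider the odd element

$$
w=[\tilde y_1,[\tilde y_2,\tilde y_3]]\in\mathcal C .
$$

By (2.8) and the Jacobi identity, $\operatorname{ad}w$ agrees on $\mathcal C$ with $\operatorname{ad}[y_1,[y_2,y_3]]$. The latter vanishes on $\mathcal C$ by (2.3). In particular $[w,w^*]=0$, so $w=0$.

By (2.8), the element $[\tilde y_2,\tilde y_3]$ then supercommutes with every $y_1\in\mathcal G$. Lemma 2.4(iii) shows that it is a scalar. Hence $[y_2,\tilde y_3]=[\tilde y_2,\tilde y_3]$ is a scalar for every $y_2\in\mathcal R$, and Lemma 2.4(ii) gives $\tilde y_3\in\mathcal L$. Since $\mathcal G$ is $\tau$-invariant and $\mathsf E$ commutes with $\tau$, the claim follows. Being odd, $\tilde y$ is traceless.

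Define the unitary group $U_t$ by $U_tA\Omega=\tau_t(A)\Omega$. Let $t_n\to+\infty$ be a sequence along which $U_{t_n}$ converges weakly to an operator $T$. This operator is normal, because it lies in the abelian von Neumann algebra generated by the $U_t$. Since $\Omega$ is cyclic for $\mathcal M'$, the $\sigma$-weak limits

$$
\Phi(A)=\lim_n\tau_{t_n}(A),\qquad\Psi(A)=\lim_n\tau_{-t_n}(A)
$$

exist for all $A\in\mathcal M$. They preserve parity and satisfy $\Phi(A)\Omega=TA\Omega$ and $\Psi(A)\Omega=T^*A\Omega$. In particular, $\Phi\Psi=\Psi\Phi$.

For $b$ as in (2.4), Lemma 2.3 gives

$$
\|[b_+,\tau_t(A)]\Omega\|\le\|[\tau^0_{-t}(b),A]\Omega\|+o(1)\to0,\qquad t\to+\infty .
$$

Thus $\Phi(A)$ supercommutes with every $b_+$. In the same way, $\Psi(A)$ supercommutes with every $b_-$. The element $X=\Phi\Psi(A)=\Psi\Phi(A)$ therefore supercommutes with $\mathcal N$. By Lemma 2.2, $X\in\mathcal C$.

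Let $y\in\mathcal G$. By (2.8), condition (B) and Lemma 2.3,

$$
\|[y,\tau_t(X)]\Omega\|=\|[\tilde y,\tau_t(X)]\Omega\|=\|[\tau_{-t}(\tilde y),X]\Omega\|\to0 .
$$

So $\Phi(X)$ supercommutes with $\mathcal G$, and it is a scalar by Lemma 2.4(iii).

We have shown that $T^2T^*$ has range in $\mathbb C\Omega$. Since $T$ is normal and $T\Omega=T^*\Omega=\Omega$, it follows that $T$ vanishes on $\Omega^\perp$. Every weak limit point of $U_t$ as $t\to+\infty$ is thus the projection onto $\Omega$. Taking adjoints gives the same as $t\to-\infty$. Hence $\tau_t(A)\to\omega(A)1$ $\sigma$-weakly for every $A\in\mathcal M$. □

## 3. Proof of Theorem 1.2.

The gas has the form (1.1). Take $\mathcal O_S=\mathcal O_\Lambda$, and let $h$ be the compression of $h_0$ to $\Lambda^c$. Let $H_S$ be $V$ plus the second quantization of the compression $h_\Lambda$ of $h_0$ to $\Lambda$.

We suppress the spin index. The coupling vectors are $g_x=1_{\Lambda^c}h_0e_x$, where $e_x$ is the unit vector at $x$ and $x$ ranges over the inner boundary $\partial\Lambda$. We put $g_x=0$ for the other sites of $\Lambda$.

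For $\operatorname{Im}z>0$, define the $\Lambda\times\Lambda$ matrices

$$
G(z)=1_\Lambda(h_0-z)^{-1}1_\Lambda,\qquad S(z)_{xy}=\langle g_x,(h-z)^{-1}g_y\rangle .
$$

The Schur complement formula gives

$$
(3.1)\qquad G(z)^{-1}=h_\Lambda-z-S(z).
$$

Let $Z$ be the finite set of critical values of the symbol $e(k)=2\sum_i\cos k_i-\mu$. The matrix spectral density of $h_0$ is real analytic outside $Z$, so $G$ continues analytically across $\mathbb R\setminus Z$. By (3.1), $S$ continues meromorphically across this set.

**LEMMA 3.1.** *Condition* (A) *holds.*

PROOF. Let $\xi\notin Z$ be such that $|\xi+\mu|<2\nu$ and $G(\xi)$ is invertible. By (3.1),

$$
\operatorname{Im}S(\xi)=G(\xi)^{-1}\operatorname{Im}G(\xi)\,(G(\xi)^{-1})^*.
$$

The left-hand side is $\pi\Gamma(\xi)$, extended by zero from $\partial\Lambda$ to $\Lambda$. Thus $\Gamma(\xi)$ and $\operatorname{Im}G(\xi)$ have the same rank.

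If $v\in\ker\operatorname{Im}G(\xi)$, then the trigonometric polynomial $\hat v$ vanishes on the level set $\{e=\xi\}$. We use a division argument familiar from discrete Rellich theorems (compare [14]). Dividing in the variable $e^{ik_1}$, write

$$
\hat v=(e-\xi)\hat w+p_0(k')+p_1(k')e^{ik_1},\qquad k'=(k_2,\dots,k_\nu),
$$

where $\hat w,p_0,p_1$ are trigonometric polynomials. For $k'$ in a nonempty open set, the equation $e(k_1,k')=\xi$ has two distinct roots $k_1$ on the circle. Hence $p_0=p_1=0$. (For $\nu=1$ they are constants and the same reasoning applies.)

So $v=(h_0-\xi)w$ with $w$ finitely supported. If $x$ maximizes or minimizes a coordinate on the support of $w$, then $v$ equals $w(x)\neq0$ at the next site outward in that direction. Since $v$ is supported in $\Lambda$, the function $w$ is supported in $\Lambda\setminus\partial\Lambda$. The rank of $\operatorname{Im}G(\xi)$ is therefore at least $|\partial\Lambda|$, and $\Gamma(\xi)$ is invertible.

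Only countably many $\xi$ with $|\xi+\mu|<2\nu$ were excluded. Since $|\mu|<2\nu$, there is a small $\xi>0$ for which both $\xi$ and $-\xi$ are allowed. Continuity gives (A). □

PROOF OF THEOREM 1.2. Let $\mathsf K$ be the compression of $-i\delta$ to $\mathcal L=\mathcal O_S\oplus\mathcal R$ with respect to the trace inner product. It is bounded and self-adjoint. It leaves $\mathcal L_\infty$ invariant, and $\tau_t=e^{it\mathsf K}$ on that space. On $\mathcal R$ it is given by

$$
(3.2)\qquad
\begin{aligned}
\mathsf Ka^*(f)&=a^*(hf)+\sum_x\langle g_x,f\rangle d_x^*,\\
\mathsf Ka(f)&=-a(hf)-\sum_x\langle f,g_x\rangle d_x .
\end{aligned}
$$

We show that $\mathsf K$ has no singular continuous spectrum. By the Schur formula, the compression of $(\mathsf K-z)^{-1}$ to $\mathcal O_S$ is the inverse of a finite matrix. By (3.2), the entries of that matrix are affine in $z$ and in the entries of $S(z)$ and $\overline{S(-\bar z)}$. The compression thus continues meromorphically across $\mathbb R\setminus(Z\cup-Z)$. On the cyclic subspace generated by $\mathcal O_S$, the singular spectral measures are consequently carried by a countable set.

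The orthogonal complement of this cyclic subspace is an invariant subspace of $\mathcal R$. There the sums in (3.2) vanish, so $\mathsf K$ agrees with the generator of the unperturbed lattice dynamics on linear fields. That generator is absolutely continuous.

By the Riemann–Lebesgue lemma, (B) therefore holds if and only if $\mathsf K$ has no traceless eigenvector in $\mathcal L_\infty$. This means exactly that there is no bound mode. Lemma 3.1 and Theorem 1.1 complete the proof. □

## 4. Examples.

PROOF OF COROLLARY 1.3. Put

$$
\mathcal Y=\{Y\in\mathcal O:[Y,\mathcal L_\infty]\subset\mathbb C\},\qquad
\mathcal Y_0=\{Y\in\mathcal O:[Y,\mathcal L_\infty]=0\}.
$$

Both spaces are closed, graded, $\tau$-invariant and closed under adjoints. In particular, $\delta$ maps the polynomials in either space into that space. The space $\mathcal Y_0\subset\mathcal Y$ is an algebra, and $[\mathcal Y,\mathcal Y]\subset\mathcal Y_0$ by the Jacobi identity.

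Clearly $\mathcal R\subset\mathcal Y$. Now

$$
\delta a^*(f)=ia^*(hf)+i\sum_j\langle g_j,f\rangle d_j^*,
$$

and the $g_j$ are linearly independent by (A). Hence $d_1,\dots,d_m\in\mathcal Y$.

(a) The element $\delta d_1$ equals $-iUd_2^*d_2d_1$ plus a term linear in the fields. Therefore

$$
(4.1)\qquad [d_2,[d_2^*,\delta d_1]]=iUd_1 .
$$

It follows that $d_1\in\mathcal Y_0$, and likewise $d_2\in\mathcal Y_0$. So every traceless element of $\mathcal L_\infty$ lies in $\mathcal R$, as does its whole orbit. On such elements $\tau_t=\tau^0_t$. Since $h$ is absolutely continuous, (B) holds.

(b) Call a site $x$ good if $a_{x\uparrow},a_{x\downarrow}\in\mathcal Y$. All sites outside $\Lambda$ are good. We have

$$
i\,\delta a_{x\sigma}=\sum_{|y-x|=1}a_{y\sigma}+(v_x-\mu)a_{x\sigma}+U_xn_{x,-\sigma}a_{x\sigma}.
$$

Let $x$ be good. If $U_x\neq0$, the computation (4.1) shows that $a_{x\uparrow},a_{x\downarrow}\in\mathcal Y_0$, so the cubic term lies in $\mathcal Y_0$. Whether or not $U_x=0$, we obtain $\sum_{|y-x|=1}a_{y\sigma}\in\mathcal Y$. Hence, if all sites with first coordinate at least $l$ are good, so are those with first coordinate $l-1$. By induction, every site is good.

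A bound mode thus has scalar brackets with all the fields. As in Lemma 2.4(ii), it equals $a(f)+a^*(f')$ plus a scalar. Moreover, $f$ and $f'$ vanish wherever $U_x\ne0$, because the fields at those sites lie in $\mathcal Y_0$. On such an operator $\delta$ acts through $h_0+v$. So a nonzero spin component of $f$ or $f'$ is an eigenfunction of $h_0+v$ that vanishes on $\{U_x\neq0\}$.

Conversely, any such eigenfunction $f$, placed in one spin component, gives the bound mode $a^*(f)$. Theorem 1.2 now applies. □

If $U_x\neq0$ wherever $v_x\neq0$, an eigenfunction as in part (b) would be an eigenfunction of $h_0$, so the gas returns to equilibrium. Without this condition an interaction need not be enough.

**EXAMPLE 4.1.** In Corollary 1.3(b), let $\nu=1$. Suppose that $U$ is nonzero exactly at $0$ and that $v$ is supported in $\{-1,1\}$. An eigenfunction with $f(0)=0$ satisfies $f(-1)=-f(1)$, so it has the form

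$$
f(x)=C\operatorname{sgn}(x)\,\zeta^{|x|},\qquad 0<|\zeta|<1 .
$$

The equations at $x=\pm1$ reduce to $v_1=v_{-1}=1/\zeta$. Thus the gas fails to return to equilibrium exactly when $v_1=v_{-1}$ and $|v_1|>1$, whatever the value of $U_0\ne0$.

The next example shows that the local part $A$ of a bound mode cannot be assumed to be linear.

**EXAMPLE 4.2.** Let $\nu=q=1$ and $v\neq0$, and let $f$ be the bound state of $h_0+v1_{\{0\}}$. Conjugate $d\Gamma(h_0)+vn_0$ by the unitary $W=1-2n_0n_1$. The result is $d\Gamma(h_0)+V$ with a local, nonquadratic $V$. It has the bound mode

$$
Wa^*(f)W=a^*(f)-2f(0)\,n_1a_0^*-2f(1)\,n_0a_1^*,
$$

and so it does not return to equilibrium.
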